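\documentclass[12pt, a4paper]{amsart}
\usepackage[hmargin=30mm, vmargin=25mm, includefoot, twoside]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathcal E}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Property A and quadratic asymptotic dimension growth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\baselineskip=16pt

\begin{abstract}
We prove that a metric space of at most exponential volume growth has Property~A if and only if its asymptotic dimension growth is at most quadratic. Otherwise the dimension growth is exponential. This establishes the converse to theorems of A.~Dranishnikov and N.~Ozawa. The exponent $2$ is optimal, already for solvable groups. The proof also shows that the chromatic number of a graph of maximal degree $\Delta$ exceeds its fractional chromatic number by a factor of at most $O(\log^2\Delta)$.
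\end{abstract}
\maketitle

\section{Introduction}

A metric space has finite asymptotic dimension, in the sense of Gromov \cite{Gro}, if it admits uniformly bounded covers with arbitrarily large Lebesgue number and a fixed bound on the multiplicity. This fails for groups as simple as $\Z\wr\Z$. Dranishnikov \cite{Dra} therefore proposed to study the least possible multiplicity, minus one, as a function $\ad_X(r)$ of the Lebesgue number $r$. The growth type of this function is a quasi-isometry invariant, called the asymptotic dimension growth of $X$.

Much of the interest in this invariant comes from Yu's Property~A, which implies the coarse Baum--Connes conjecture for spaces of bounded geometry \cite{Yu}. Dranishnikov \cite{Dra} deduced Property~A from polynomial dimension growth, and Ozawa \cite{Oza} deduced it from subexponential dimension growth. Arzhantseva, Niblo, Wright and Zhang \cite{ANWZ} characterized dimension growth by families of finite sets of the kind used to verify Property~A. In this way they upgraded the Property~A theorem of \v Spakula and Wright \cite{SW}, for geodesic coarse median spaces of finite rank and at most exponential volume growth, to subexponential dimension growth.

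These results leave a basic question: does Property~A itself force the dimension growth to be subexponential? To the best of our knowledge this has remained open, even for solvable groups. Oppenheim \cite{Opp} introduced an invariant lying between the two properties. Dranishnikov and Sapir \cite{DS} obtained exponential lower bounds, for some solvable groups among others, when the diameters of the covering sets are constrained as well.

In this paper, we answer the question affirmatively, with a bound that depends only on the volume of balls. Write $V_X(r)=\sup_{x\in X}\sharp B(x,r)$.

\begin{thm}\label{thm a}
There is an absolute constant $C$ with the following property. Let $X$ be a metric space of bounded geometry with Property~A, and let $r>0$. Then $X$ can be coloured with at most $C\log^2(2V_X(r))$ colours so that the $r$-components of the colour classes are uniformly bounded. In particular,
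$$\ad_X(r)\le C\log^2\big(2V_X(2r)\big).$$
\end{thm}

Together with Ozawa's theorem, this gives a characterization of Property~A, and a gap in the possible dimension growths.

\begin{thm}\label{thm b}
Let $X$ be a metric space of at most exponential volume growth, for instance a finitely generated group or a connected graph of bounded degree. Then the following are equivalent:
\begin{enumerate}[1)]
\item $X$ has Property~A;
\item $\ad_X(r)=O(r^2)$;
\item $\liminf_{r\to\infty}r^{-1}\log(1+\ad_X(r))=0$.
\end{enumerate}
Thus the asymptotic dimension growth of $X$ is either at most quadratic or exponential.
\end{thm}

For example, every finitely generated amenable group has at most quadratic dimension growth. So does every finitely generated linear group, by \cite{GHW}. For finitely generated groups, the sufficient conditions of Dranishnikov, Ozawa and Oppenheim are all equivalent to Property~A.

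The exponent $2$ cannot be lowered, as the solvable group $\Z\wr(\Z\wr\Z)$ shows.

\begin{thm}\label{thm c}
Let $H$ be a finitely generated amenable group of exponential growth, and let $G=\Z\wr H$. Then there are $c,c'>0$ such that, for all large $r$,
$$c\,\frac{r^2}{\log^3 r}\le \ad_G(r)\le c'r^2 .$$
\end{thm}

We do not know whether the logarithmic factor in the lower bound is needed.

Property~A provides random partitions into bounded pieces which rarely cut a given $r$-ball; see also \cite{Ele}. The standard way to turn such partitions into a cover is to sample them and apply the Lov\'asz Local Lemma, as in \cite{KL,BY}. The number of samples then depends on the volume of balls at the scale of the \emph{pieces}, over which Property~A gives no control. Our main step is a rounding theorem, Theorem~\ref{rounding}, in which only the volume at scale $r$ appears. It has a purely combinatorial consequence. Lov\'asz \cite{Lov} proved that the chromatic number $\chi$ and the fractional chromatic number $\chi_f$ of a graph on $n$ vertices satisfy $\chi\le(1+\log n)\chi_f$. We remove the dependence on $n$.

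\begin{thm}\label{thm d}
There is an absolute constant $C$ such that every finite graph of maximal degree at most $\Delta$, where $\Delta\ge2$, satisfies $\chi\le C\chi_f\log^2\Delta$.
\end{thm}

The rounding theorem is proved by repeatedly halving a large sample, as is customary in discrepancy theory \cite{Mat}. Here the choice of the half varies from point to point, and is governed by $N$ Lipschitz functions. We find these functions by minimizing the top eigenvalue of a weighted adjacency matrix. The key observation is that each eigenvalue near the top supplies $N$ directions in which to perturb a minimizer, but imposes only one linear constraint. Counting variables against constraints goes back to Beck and Fiala \cite{BF}, and it is combined with second-order estimates of a potential in, for example, \cite{PV}. Proving instability by taking the trace of a second variation is an idea of Lawson and Simons \cite{LS}.

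Section~2 contains background on dimension growth, Property~A and eigenvalues. In Section~3 we prove the rounding theorem and Theorems~\ref{thm a}, \ref{thm b} and~\ref{thm d}, assuming an equidistribution lemma for Lipschitz functions. That lemma is proved in Section~4. Section~5 treats wreath products and contains the proof of Theorem~\ref{thm c}.

\section{Preliminaries}

\subsection{Asymptotic Dimension Growth}
Let $(X,d)$ be a metric space. Balls are closed. We say that $X$ has \emph{bounded geometry} if $V_X(r)<\infty$ for all $r$, and \emph{at most exponential volume growth} if $V_X(r)\le ae^{ar}$ for some $a>0$ and all $r$. All metric spaces below have bounded geometry. A family of subsets is \emph{uniformly bounded} if their diameters have a common finite bound.

\begin{defn}[\cite{Dra}]
For $r>0$, let $\ad_X(r)$ be the least $n$ for which $X$ has a uniformly bounded cover such that every point lies in at most $n+1$ members, and every subset of diameter at most $r$ lies in some member.
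\end{defn}

Other conventions for the Lebesgue number, such as that of \cite{ANWZ}, lead to the same growth type. The \emph{$r$-components} of a subset $Y\subseteq X$ are the classes of the equivalence relation on $Y$ generated by $d(x,y)\le r$. Following \cite{DS}, we also consider the least number $\col_X(r)$ of colours in a colouring of $X$ whose colour classes have uniformly bounded $r$-components.

\begin{lem}\label{ad col}
We have $1+\ad_X(r)\le \col_X(2r)\le V_X(2r)$.
\end{lem}

\begin{proof}
Given a colouring, cover $X$ by the $r$-neighbourhoods of the $2r$-components of the colour classes. Those coming from one colour are disjoint, and every set of diameter at most $r$ lies in one of the neighbourhoods. This proves the first inequality. For the second, colour $X$ greedily so that distinct points at distance at most $2r$ get different colours.
\end{proof}

\subsection{Property A}
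We use the following form of the definition, which is equivalent to Yu's for spaces of bounded geometry \cite{HR}.

\begin{defn}
A space $X$ has \emph{Property~A} if for all $r,\varepsilon>0$ there are $S>0$ and probability measures $\xi_x$, $x\in X$, such that $\xi_x$ is supported in $B(x,S)$, and $\|\xi_x-\xi_y\|_1\le\varepsilon$ whenever $d(x,y)\le r$.
\end{defn}

The next lemma is a standard use of correlated sampling \cite{KT}.

\begin{lem}\label{partitions}
Suppose that $X$ has Property~A, and let $r>0$. There is $S>0$ such that every finite subset $Y\subseteq X$ admits a random partition, into pieces of diameter at most $2S$, with the following property. For each $x\in Y$, the set $B(x,r)\cap Y$ lies in a single piece with probability at least $1/2$.
\end{lem}

\begin{proof}
Take $S$ and $(\xi_x)$ for $r$ and $\varepsilon=1/(3V_X(r))$. Let $Z$ be the union of the supports of the $\xi_x$ with $x\in Y$, and choose independent uniformly distributed points $(a_n,t_n)\in Z\times[0,1]$, $n\ge1$. Label $x\in Y$ by $a_n$, where $n$ is least with $t_n<\xi_x(a_n)$, and partition $Y$ according to the labels. The pieces have diameter at most $2S$.

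Put $B=B(x,r)\cap Y$, and consider the least $n$ with $t_n<\max_{y\in B}\xi_y(a_n)$. If also $t_n<\min_{y\in B}\xi_y(a_n)$, then all points of $B$ have the same label. This happens with probability
$$\frac{\sum_{a}\min_{y\in B}\xi_y(a)}{\sum_a\max_{y\in B}\xi_y(a)}\ge\frac{1-\varepsilon V_X(r)}{1+\varepsilon V_X(r)}=\frac12. \qedhere$$
\end{proof}

We need Ozawa's theorem with a lower limit in the hypothesis. We include the short proof, which is the averaging argument of \cite[Theorem~5.3.15]{BO} and \cite{SW}.

\begin{prop}[\cite{Oza}]\label{ozawa}
If $\liminf_{r\to\infty}r^{-1}\log(1+\ad_X(r))=0$, then $X$ has Property~A.
\end{prop}

\begin{proof}
Fix $s,\varepsilon>0$. Choose $r$ such that $m=1+\ad_X(r)$ and $n=\lfloor r/2s\rfloor-1$ satisfy $n\ge1$ and $4\log m\le\varepsilon n$. Let $\mathcal U$ be a cover realizing $\ad_X(r)$. For $0\le j\le n+1$, put
$$S(x,j)=\{U\in\mathcal U: B(x,js)\subseteq U\}.$$
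These sets are non-empty and have at most $m$ elements. If $d(x,y)\le s$ and $1\le j\le n$, then both $S(x,j)$ and $S(y,j)$ contain $S(x,j+1)$ and are contained in $S(x,j-1)$. So the uniform measures on them are at $\ell^1$-distance at most
$$2\Big(1-\frac{\sharp S(x,j+1)}{\sharp S(x,j-1)}\Big)\le 2\log\frac{\sharp S(x,j-1)}{\sharp S(x,j+1)}.$$
Let $\xi_x$ be the average, over $1\le j\le n$, of the uniform measures on $S(x,j)$. The logarithms telescope, giving $\|\xi_x-\xi_y\|_1\le 4\log m/n\le\varepsilon$. Finally, push the measures forward to $X$ by choosing a point in each $U$.
\end{proof}

\subsection{Eigenvalues and Traces}\label{linear algebra}
Let $H$ be a symmetric matrix with non-negative entries, indexed by the vertices of a finite connected graph, whose entries on the edges are positive. Let $\lambda=\lambda_1\ge\lambda_2\ge\cdots$ be its eigenvalues, and $u_1,u_2,\ldots$ a corresponding orthonormal basis of eigenvectors. By the Perron--Frobenius theorem, $\lambda$ is simple and equals the operator norm of $H$, and we may take $u_1$ strictly positive. Hence every entry of $H$ is at most $\lambda$. Moreover, $\lambda$ is a non-decreasing function of the entries.

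If $H$ depends smoothly on a real parameter, then so does $\lambda$, and (see \cite[Chapter~II]{Kat})
\begin{equation}\label{perturbation}
\lambda'=\langle u_1,H'u_1\rangle,\qquad
\lambda''=\langle u_1,H''u_1\rangle+2\sum_{j\ge2}\frac{\langle u_j,H'u_1\rangle^2}{\lambda-\lambda_j}.
\end{equation}

For a quadratic form $Q$ on a Euclidean space $E$, we write $\tr Q$ for the sum of its values on an orthonormal basis, and $\|Q\|$ for the maximum of $|Q|$ on the unit sphere. Let $E'\subseteq E$ have codimension at most $n$. Extending an orthonormal basis of $E'$ to one of $E$, we see that
\begin{equation}\label{trace}
\tr(Q|_{E'})\le\tr Q+n\|Q\|,\qquad\text{and}\qquad \tr(Q|_{E'})\le\tr Q\ \text{ if }Q\ge0.
\end{equation}

\section{Characterization of Property A}

Throughout this section and the next, $\Delta\ge2$, and $\Gamma$ is a finite simple graph with vertex set $Y$ and maximal degree at most $\Delta$.

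\subsection{The rounding theorem}
Suppose that we are given a set $\Omega$, and a subset $\Omega_x\subseteq\Omega$ for each $x\in Y$.

\begin{defn}
A \emph{partial selection} is a map $\sigma\colon\dom\sigma\to\Omega$, where $\dom\sigma\subseteq Y$, such that:
\begin{enumerate}[i)]
\item $\sigma(x)\in\Omega_x$ for all $x\in\dom\sigma$;
\item $\sigma(x)=\sigma(y)$ whenever $x,y\in\dom\sigma$ are adjacent.
\end{enumerate}
A list of $N$ partial selections has \emph{density at least $\rho$} if every vertex lies in the domains of at least $\rho N$ of them.
\end{defn}

\begin{thm}\label{rounding}
There is an absolute constant $C$ with the following property. If $\Omega$ is a finite probability space and every $\Omega_x$ has probability at least $\theta>0$, then $Y$ is covered by the domains of at most $C\theta^{-1}\log^2\Delta$ partial selections.
\end{thm}

The proof rests on the following lemma, which we prove in Section~\ref{sec:equi}. Note that its hypothesis does not involve the size of $Y$, and that the coefficients may depend on the vertex in an arbitrary way.

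\begin{lem}\label{main lemma}
Let $M,N$ be positive integers with
\begin{equation}\label{size}
N\ge 10^{14}M^{12}\log_2^2(\Delta N),
\end{equation}
and let $c_i^+,c_i^-\colon Y\to[-1,1]$ be functions, $1\le i\le N$. Then there are functions $z_1,\ldots,z_N\colon Y\to[0,\pi]$ satisfying:
\begin{enumerate}[i)]
\item $|z_i(x)-z_i(y)|\le 1/M$ for all $i$ and all adjacent $x,y$;
\item for all $x\in Y$, all $k=1,\ldots,M$ and both signs,
$$\Big|\frac1N\sum_{i=1}^Nc_i^\pm(x)\cos\big(kz_i(x)\big)\Big|\le\frac1M.$$
\end{enumerate}
\end{lem}

It allows us to halve a list of partial selections at a small cost in density.

\begin{lem}\label{halving}
Suppose that $M\ge2$ and that \eqref{size} holds. If there is a list of $2N$ partial selections of density at least $\rho$, then there is a list of $N$ partial selections of density at least $\rho-13/\sqrt M$.
\end{lem}

\begin{proof}
Write the list as $\sigma_i^+,\sigma_i^-$, $1\le i\le N$. Let $c_i^\pm$ be the characteristic function of $\dom\sigma_i^\pm$, and take $z_i$ from Lemma~\ref{main lemma}. Put $\eta=1/\sqrt M$ and define
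$$\sigma_i(x)=\begin{cases}
\sigma_i^+(x)&\text{if }x\in\dom\sigma_i^+\text{ and }z_i(x)<\pi/2-\eta,\\
\sigma_i^-(x)&\text{if }x\in\dom\sigma_i^-\text{ and }z_i(x)>\pi/2+\eta,
\end{cases}$$
leaving $\sigma_i(x)$ undefined otherwise. Since $1/M<2\eta$, two adjacent vertices of $\dom\sigma_i$ fall under the same case. So $\sigma_i$ is a partial selection.

Let $h\colon[0,\pi]\to[0,1]$ equal $1$ on $[0,\pi/2-2\eta]$, equal $0$ on $[\pi/2-\eta,\pi]$, and be affine in between. The number of indices $i$ with $x\in\dom\sigma_i$ is at least
\begin{equation}\label{count}
\sum_{i=1}^N\Big(c_i^+(x)\,h(z_i(x))+c_i^-(x)\,h(\pi-z_i(x))\Big).
\end{equation}
Expand $h(t)=\sum_{k\ge0}h_k\cos kt$. We have $h_0=\frac12-\frac{3\eta}{2\pi}\ge\frac{1-\eta}2$. For $k\ge1$, integration by parts gives
$$|h_k|=\frac2{\pi k\eta}\Big|\int_{\pi/2-2\eta}^{\pi/2-\eta}\sin kt\,dt\Big|\le\frac2{\eta k^2}.$$
Using Lemma~\ref{main lemma}\,ii) for $k\le M$, and the trivial bound for $k>M$, we get
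$$\Big|\frac1N\sum_ic_i^+(x)\big(h(z_i(x))-h_0\big)\Big|\le\frac2\eta\Big(\frac2M+\frac1M\Big)=6\eta.$$
The same bound holds for the terms with $c_i^-$, because $\cos k(\pi-t)=(-1)^k\cos kt$. Since $\sum_i(c_i^+(x)+c_i^-(x))$ lies between $2\rho N$ and $2N$, the sum \eqref{count} is at least $(\rho-13\eta)N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rounding}]
First suppose that $\theta=1/2$. Fix an absolute constant $m\ge2$ so large that the integers $M_j=\lceil m2^{j/24}\rceil$ satisfy
$$\sum_{j\ge0}13/\sqrt{M_j}<1/3.$$
Put $N_0=\lceil C_0\log^2\Delta\rceil$ and $N_j=2^jN_0$. Then
$$\frac{M_j^{12}\log_2^2(\Delta N_j)}{N_j}\le(2m)^{12}\,\frac{(1+j)^2}{2^{j/2}}\cdot\frac{\log_2^2(\Delta N_0)}{N_0}.$$
The middle factor is bounded in $j$, and the last factor tends to $0$ as $C_0\to\infty$, uniformly in $\Delta\ge2$. So we may fix an absolute constant $C_0$ such that every pair $(M_j,N_j)$ satisfies \eqref{size}.

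Each $\omega\in\Omega$ defines a partial selection, with constant value $\omega$ and domain $\{x:\omega\in\Omega_x\}$. As $Y$ is finite, the law of large numbers provides $J\ge 1$ and a list of $N_J$ such partial selections of density at least $1/3$. Apply Lemma~\ref{halving} with $(M_j,N_j)$ for $j=J-1,\ldots,0$. We obtain a list of $N_0$ partial selections of positive density, and their domains cover $Y$.

For general $\theta\le 1$, put $k=\lceil1/\theta\rceil$. Replace $\Omega$ by $\Omega^k$, and $\Omega_x$ by the set of tuples having at least one coordinate in $\Omega_x$. This set has probability at least $1-(1-\theta)^k\ge1/2$, so the first case applies. Each resulting partial selection $\sigma=(\sigma^1,\ldots,\sigma^k)$ gives $k$ partial selections for the original sets, by restricting $\sigma^l$ to $\{x\in\dom\sigma:\sigma^l(x)\in\Omega_x\}$. Their domains cover $\dom\sigma$. In total we use at most $kN_0\le 2N_0/\theta$ partial selections.
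\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm a}]
Take $S$ from Lemma~\ref{partitions}, and let $Y\subseteq X$ be finite. Let $\Gamma$ join distinct points of $Y$ at distance at most $r$, and put $\Delta=2V_X(r)$. Let $\Omega$ be the set of partitions of $Y$ into pieces of diameter at most $2S$, with the probability measure given by the lemma. Let $\Omega_x$ consist of those partitions in which $B(x,r)\cap Y$ lies in a single piece.

A partial selection $\sigma$ is constant on each $r$-component of its domain, say with value $\mathcal P$. For each $x$ in this component we have $\mathcal P\in\Omega_x$, so all neighbours of $x$ lie in the same piece of $\mathcal P$ as $x$. Hence the component lies in one piece, and has diameter at most $2S$. By Theorem~\ref{rounding}, $Y$ can therefore be coloured with at most $2C\log^2\Delta$ colours so that all monochromatic $r$-components have diameter at most $2S$.

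Neither bound depends on $Y$. Exhaust the countable set $X$ by finite subsets, and pass to a subsequence along which the colourings converge pointwise. A finite monochromatic chain with steps at most $r$ in the limit colouring is also monochromatic in one of the approximating colourings. So its ends are at distance at most $2S$. This proves the first assertion, and the second follows from Lemma~\ref{ad col}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm b}]
Since $\log V_X(2r)=O(r)$, Theorem~\ref{thm a} gives $1)\Rightarrow2)$. The implication $2)\Rightarrow3)$ is clear, and $3)\Rightarrow1)$ is Proposition~\ref{ozawa}. If 3) fails, then $\ad_X(r)\ge e^{cr}$ for some $c>0$ and all large $r$. An exponential upper bound is given by Lemma~\ref{ad col}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm d}]
By the definition of $\chi_f$, the set $\Omega$ of independent sets carries a probability measure such that each $\Omega_x=\{I\in\Omega:x\in I\}$ has probability at least $1/\chi_f$. If two adjacent vertices were in the domain of a partial selection, they would belong to a common independent set. So the domains of partial selections are independent, and Theorem~\ref{rounding} applies.
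\end{proof}

\section{Equidistribution of Lipschitz functions}\label{sec:equi}

This section is devoted to the proof of Lemma~\ref{main lemma}. Treating the components separately, we may assume that $\Gamma$ is connected.

Orient the edges arbitrarily. For a function $f$ on $Y$ and an edge $e$ from $x$ to $y$, write
$$\nabla f(e)=f(y)-f(x),\qquad \overline f(e)=\tfrac12\big(f(x)+f(y)\big).$$
Then $\nabla(fg)=\overline f\,\nabla g+\overline g\,\nabla f$, and $(\overline f)^2\le\overline{f^2}$. In sums over edges, each edge is counted once.

Put $L=2M$, and let $p$ be the least even integer with $p\ge2\log_2(\Delta N)+2$. Then $p\le4\log_2(\Delta N)$, so \eqref{size} gives
\begin{equation}\label{parameters}
N\ge10^9p^2L^{12},\qquad 2^p\ge4\Delta^2N^2\ge4(\Delta+4L^2).
\end{equation}
For every $t\ge0$ we have
\begin{equation}\label{elementary}
\max\{t^{p-2},t^{p-1}\}\le \frac1N+2t^p.
\end{equation}
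Indeed, the left side is at most $2t^p$ if $t^2\ge1/2$, and at most $2^{-(p-2)/2}\le1/N$ otherwise.

\subsection{The minimization problem}
Let $z=(z_1,\ldots,z_N)$ be a tuple of real functions on $Y$. For each of the $L$ pairs $\tau=(\pm,k)$ with $1\le k\le M$, put
$$w_\tau(x)=\frac LN\sum_{i=1}^Nc_i^\pm(x)\cos\big(kz_i(x)\big).$$
With $\Psi(t)=(Lt)^p$, define
$$D(x)=\sum_\tau w_\tau(x)^p,\qquad A(e)=1+\sum_{i=1}^N\Psi\big(\nabla z_i(e)\big).$$
Let $H(z)$ be the symmetric matrix with diagonal entries $D(x)$, with entries $A(e)$ on the edges, and with zeros elsewhere. Since $p$ is even, it is a matrix of the kind considered in Section~\ref{linear algebra}. Denote its top eigenvalue by $\lambda(z)$.

The map $t\mapsto\arccos(\cos t)$ from $\R$ to $[0,\pi]$ is $1$-Lipschitz and preserves each function $\cos kt$. Composing the $z_i$ with it leaves $D$ unchanged and does not increase $A$. So $\lambda(z)$ attains its minimum over all real-valued tuples at some tuple with values in $[0,\pi]$. \emph{We fix such a minimizer $z$}, and write $H=H(z)$ and $\lambda=\lambda(z)$.

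If $\lambda\le2^p$, then all entries of $H$ are at most $2^p$. Hence $L|\nabla z_i|\le2$ and $|w_\tau|\le2$, which are the two conclusions of Lemma~\ref{main lemma}. So we assume from now on that
\begin{equation}\label{assumption}
\lambda>2^p\ge4(\Delta+4L^2),
\end{equation}
and derive a contradiction.

Write $\partial_i$ for the derivative with respect to $z_i(x)$. For $\tau=(\pm,k)$, the mixed second derivatives of $w_\tau(x)$ vanish, and
\begin{equation}\label{derivatives}
|\partial_iw_\tau|\le\frac{L^2}N,\qquad|\partial_i^2w_\tau|\le\frac{L^3}N,\qquad\sum_i\partial_i^2w_\tau=-k^2w_\tau.
\end{equation}
Put $r_i=L|\nabla z_i|$ and $F_i=\partial_iD$. By \eqref{elementary}, and since $L\le N$ and $D\le\lambda$,
\begin{equation}\label{sums}
\sum_ir_i^{p-2}\le2A,\qquad\sum_\tau|w_\tau|^{q}\le1+2D\le3\lambda\quad\text{for }q=p-2,\ p-1.
\end{equation}
In particular,
\begin{equation}\label{force}
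|F_i|\le\frac{pL^2}N(1+2D)\le\frac{3pL^2\lambda}N.
\end{equation}

\subsection{The first variation}
Let $\psi=u_1$ be the positive unit eigenvector of $H$, and put $\omega(e)=\psi(x)\psi(y)$ for an edge $e$ with ends $x,y$. For a real function $f$ on $Y$, define
$$\|f\|^2=\sum_x\psi^2f^2,\qquad\E(f)=\sum_e\omega A\,(\nabla f)^2.$$
Multiplying the equation $\lambda\psi=H\psi$ by $\psi f^2$ and summing, we obtain
\begin{equation}\label{eigen}
\lambda\|f\|^2=\sum_x\psi^2Df^2+2\sum_e\omega A\,\overline{f^2}.
\end{equation}
Subtracting $\langle\psi f,H\psi f\rangle$ gives the usual ground state identity
\begin{equation}\label{ground}
\langle\psi f,(\lambda-H)\psi f\rangle=\E(f).
\end{equation}
For each $i$, we also put
$$a_i(f)=\sum_e\omega\,r_i^p\,\overline{f^2},\qquad b_i(f)=\sum_e\omega\,r_i^{p-2}(\nabla f)^2.$$
As $|\Psi'(\nabla z_i)|=pLr_i^{p-1}$, the Cauchy--Schwarz inequality and \eqref{sums} give
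\begin{equation}\label{CS}
\sum_e\omega\,\big|\Psi'(\nabla z_i)\,\overline f\,\nabla g\big|\le pL\sqrt{a_i(f)\,b_i(g)},\qquad\sum_ib_i(f)\le2\E(f).
\end{equation}

The next lemma is an inequality of Caccioppoli type. It is here that we use the boundedness of the $z_i$.

\begin{lem}\label{caccioppoli}
For every $i$ and every function $f$,
$$a_i(f)\le\frac{2L^2}N\sum_x\psi^2(1+2D)f^2+16L^2b_i(f).$$
\end{lem}

\begin{proof}
Since $z$ is a minimizer, the derivative of $\lambda$ vanishes when $z_i$ is varied in the direction of any function $g$. By \eqref{perturbation}, this means that
$$\sum_x\psi^2F_i\,g+2\sum_e\omega\,\Psi'(\nabla z_i)\nabla g=0.$$
Take $g=\zeta f^2$, where $\zeta=z_i-\pi/2$. Then $|\zeta|\le2$ and $\nabla g=\overline{f^2}\,\nabla z_i+2\,\overline\zeta\;\overline f\,\nabla f$. Using $t\Psi'(t)=p\Psi(t)$, \eqref{force} and \eqref{CS}, we get
$$2p\,a_i(f)\le\frac{2pL^2}N\sum_x\psi^2(1+2D)f^2+8pL\sqrt{a_i(f)\,b_i(f)}.$$
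Divide by $2p$, and use $4L\sqrt{a_ib_i}\le\frac12a_i+8L^2b_i$.
\end{proof}

\subsection{Eigenvalues near the top}
Put
$$\mu=\frac1{10^5pL^6}.$$
Then $65L^2\mu\le1/4$, and $N\mu\ge1$ by \eqref{parameters}. Let $n\ge1$ be the number of eigenvalues $\lambda_j$ of $H$ with $\lambda-\lambda_j\le\mu\lambda$, counted with multiplicity. The functions $\varphi_j=u_j/\psi$ are orthonormal for the norm $\|\cdot\|$. By \eqref{ground}, they are also orthogonal for $\E$, and $\E(\varphi_j)=\lambda-\lambda_j$. Thus
\begin{equation}\label{low high}
\E(\varphi_j)\le\mu\lambda\ \text{ for }j\le n,\qquad\|f\|^2\le\frac{\E(f)}{\mu\lambda}\ \text{ for }f\in\operatorname{span}\{\varphi_j:j>n\}.
\end{equation}
We first show that the diagonal of $H$ makes a definite contribution to each of the top $n$ eigenvalues.

\begin{lem}\label{diagonal}
For $j\le n$ we have $\displaystyle\sum_x\psi^2D\varphi_j^2\ge\frac\lambda{18L^2}$.
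\end{lem}

\begin{proof}
Let $f=\varphi_j$ and $\delta=\sum_x\psi^2Df^2$. The adjacency matrix of $\Gamma$ has norm at most $\Delta$, and $A\ge1$. Hence
$$2\sum_e\omega\,\overline{f^2}=2\sum_{e=\{x,y\}}(\psi f)(x)\,(\psi f)(y)+\sum_e\omega(\nabla f)^2\le\Delta+\E(f).$$
Summing Lemma~\ref{caccioppoli} over $i$ and using \eqref{CS}, we get
$$\sum_ia_i(f)\le2L^2+4L^2\delta+32L^2\E(f).$$
Now \eqref{eigen} reads $\lambda=\delta+2\sum_e\omega\overline{f^2}+2\sum_ia_i(f)$, so
$$\lambda\le(\Delta+4L^2)+9L^2\delta+65L^2\E(f)\le\frac\lambda4+9L^2\delta+\frac\lambda4,$$
by \eqref{assumption} and \eqref{low high}. The lemma follows.
\end{proof}

\subsection{The second variation}
Let $E$ be the space of tuples $v=(v_1,\ldots,v_N)$ with each $v_i\in\operatorname{span}\{\varphi_1,\ldots,\varphi_n\}$. We give it the Euclidean norm $(\sum_i\|v_i\|^2)^{1/2}$. It has the orthonormal basis $\varphi_j\mathbf e_i$, $j\le n$, $i\le N$, where $\varphi\mathbf e_i$ has $i$-th entry $\varphi$ and all other entries zero.

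For $v\in E$, let $H'_v$ be the derivative of $H(z+tv)$ at $t=0$. It depends linearly on $v$, so the subspace
$$E'=\{v\in E:\langle u_j,H'_v\psi\rangle=0\text{ for }2\le j\le n\}$$
has codimension less than $n$. By \eqref{perturbation}, for $v\in E'$ the second derivative of $\lambda(z+tv)$ at $t=0$ is $Q_1(v)+Q_2(v)+Q_3(v)+Q_4(v)$, where
\begin{align*}
Q_1(v)&=p\sum_x\psi^2\sum_\tau w_\tau^{p-1}\sum_i(\partial_i^2w_\tau)\,v_i^2,\\
Q_2(v)&=p(p-1)\sum_x\psi^2\sum_\tau w_\tau^{p-2}\Big(\sum_i(\partial_iw_\tau)\,v_i\Big)^2,\\
Q_3(v)&=2p(p-1)L^2\sum_ib_i(v_i),\\
Q_4(v)&=2\sum_{j>n}\frac{\langle u_j,H'_v\psi\rangle^2}{\lambda-\lambda_j}.
\end{align*}
We regard these as quadratic forms on all of $E$. The last three are non-negative. Since $z$ is a minimizer, the sum of the four is non-negative on $E'$. So \eqref{trace} gives
\begin{equation}\label{stability}
0\le\tr Q_1+n\|Q_1\|+\tr Q_2+\tr Q_3+\tr Q_4.
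\end{equation}

\begin{lem}\label{three forms}
The following estimates hold:
\begin{gather*}
\tr Q_1\le-\frac{p}{18L^2}\,n\lambda,\qquad\|Q_1\|\le\frac{3pL^3}N\,\lambda,\\
\tr Q_2\le\frac{3p^2L^4}N\,n\lambda,\qquad\tr Q_3\le4p^2L^2\mu\,n\lambda.
\end{gather*}
\end{lem}

\begin{proof}
By the last identity in \eqref{derivatives}, and since $p$ is even,
$$\tr Q_1=-p\sum_{j\le n}\sum_x\psi^2\varphi_j^2\sum_{\tau=(\pm,k)}k^2w_\tau^p\le-p\sum_{j\le n}\sum_x\psi^2D\varphi_j^2.$$
So the first estimate follows from Lemma~\ref{diagonal}. By \eqref{derivatives} and \eqref{sums}, the coefficient of $\psi(x)^2v_i(x)^2$ in $Q_1$ has absolute value at most $3p\lambda L^3/N$, which gives the second. Similarly, $Q_2(\varphi_j\mathbf e_i)\le3p^2\lambda L^4/N^2$, and we sum over the $nN$ basis vectors to get the third. Finally, \eqref{CS} and \eqref{low high} give
\begin{equation}\label{sum b}
\sum_{j\le n}\sum_ib_i(\varphi_j)\le2n\mu\lambda,
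\end{equation}
and this implies the fourth.
\end{proof}

\begin{lem}\label{fourth form}
We have $\displaystyle\tr Q_4\le\Big(\frac{36p^2L^4}{N\mu}+1216\,p^2L^4\mu\Big)n\lambda$.
\end{lem}

\begin{proof}
If $H$ has only $n$ eigenvalues, then $Q_4=0$. Otherwise, the Cauchy--Schwarz inequality shows that
$$Q_4(v)=2\max_f\,\langle\psi f,H'_v\psi\rangle^2,$$
where $f$ ranges over the functions in $\operatorname{span}\{\varphi_l:l>n\}$ with $\E(f)=1$. For such $f$ we have $\|f\|^2\le1/(\mu\lambda)$ by \eqref{low high}, and $b_i(f)\le2$ by \eqref{CS}. Since $1+2D\le3\lambda$ and $N\mu\ge1$, Lemma~\ref{caccioppoli} gives
$$a_i(f)\le\frac{6L^2}{N\mu}+32L^2\le38L^2.$$
Now let $v=\varphi_j\mathbf e_i$ with $j\le n$. Then
$$\langle\psi f,H'_v\psi\rangle=\sum_x\psi^2F_i\,f\varphi_j+2\sum_e\omega\,\Psi'(\nabla z_i)\,\overline f\,\nabla\varphi_j.$$
By \eqref{force} and \eqref{CS}, the absolute value of this is at most
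$$\frac{3pL^2\lambda}{N\sqrt{\mu\lambda}}+2pL\sqrt{38L^2\,b_i(\varphi_j)}.$$
Using $(s+t)^2\le2s^2+2t^2$, we conclude that
$$Q_4(\varphi_j\mathbf e_i)\le\frac{36p^2L^4\lambda}{N^2\mu}+608\,p^2L^4\,b_i(\varphi_j).$$
Sum over $i\le N$ and $j\le n$, and apply \eqref{sum b}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{main lemma}]
Insert Lemmas~\ref{three forms} and~\ref{fourth form} into \eqref{stability}, and divide by $n\lambda$. Since $\mu\le1$, we obtain
$$\frac p{18L^2}\le1220\,p^2L^4\mu+\frac{42\,p^2L^4}{N\mu}.$$
By the choice of $\mu$ and by \eqref{parameters}, the right side is at most
$$\Big(\frac{1220}{10^5}+\frac{42}{10^4}\Big)\frac p{L^2}<\frac p{50L^2}.$$
This contradiction shows that \eqref{assumption} is false. So $\lambda\le2^p$, and the minimizer $z$ has the required properties.
\end{proof}

\section{Wreath products}

In this section, we prove Theorem~\ref{thm c}. As in \cite{DS}, the lower bound comes from free abelian subgroups of large rank with short generators. We equip $\Z^k$ with the $\ell^1$ metric, and estimate its dimension function by combining concentration of measure with the Lebesgue covering theorem.

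\begin{lem}\label{lattice}
Let $k\ge1$ and $R=\sqrt{2k\log(2k+2)}$. Then $\ad_{\Z^k}(2R)\ge k$.
\end{lem}

\begin{proof}
Suppose not, and take a cover of multiplicity at most $k$ realizing $\ad_{\Z^k}(2R)$. Assign to each $x$ a member of the cover containing $B(x,R)$, and let $\mathcal P$ be the partition of $\Z^k$ into the fibres of this assignment. It is uniformly bounded. Every ball $B(y,R)$ meets at most $k$ pieces of $\mathcal P$, because $y$ belongs to the member assigned to each point of this ball.

For $t\in\R^k$, define a product probability measure on $\Z^k$ by
$$\nu_t(x)=\prod_{i=1}^k\max\{0,1-|t_i-x_i|\}.$$
It depends continuously on $t$, and is supported on the vertices of a unit cube containing $t$. Put $\varepsilon=1/(2k+2)$.

\textbf{Claim:} there are no $k+1$ disjoint unions of pieces of $\mathcal P$, each of $\nu_t$-measure at least $\varepsilon$.

Indeed, let $\nu_t(Z)\ge\varepsilon$. By the bounded differences inequality \cite{McD}, the function $d(\cdot,Z)$ deviates from its mean by at least $u$, in either given direction, with probability at most $e^{-2u^2/k}$. For $u=R/2$ this bound equals $\varepsilon$. The lower tail shows that the mean is at most $R/2$. The upper tail then shows that $d(y,Z)\le R$ with probability at least $1-\varepsilon$. Given $k+1$ sets as in the claim, some point $y$ is therefore within $R$ of all of them. So $B(y,R)$ meets $k+1$ pieces, which is impossible.

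By the claim, at most $k$ pieces have $\nu_t$-measure greater than $\varepsilon$. At least one piece does. Otherwise, adding pieces one at a time, we could form $k$ disjoint unions with measures in $[\varepsilon,2\varepsilon)$. Their complement would have measure greater than $1-2k\varepsilon=2\varepsilon$, contrary to the claim.

Thus the sets $\{t\in\R^k:\nu_t(P)>\varepsilon\}$, $P\in\mathcal P$, form a uniformly bounded open cover of $\R^k$ of multiplicity at most $k$. This contradicts the Lebesgue covering theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm c}]
The group $G$ is amenable, so it has Property~A, and the upper bound follows from Theorem~\ref{thm b}.

For the lower bound, we may use the generating set of $G$ consisting of generators of $H$ and a generator $a$ of the copy of $\Z$ at the identity. Since $H$ has exponential growth, there is $\kappa>0$ such that, for every $k\ge2$, we can choose distinct $h_1,\ldots,h_k\in H$ for which the elements $h_iah_i^{-1}$ have length at most $\kappa\log k$. These elements define an injective homomorphism $\Z^k\to G$, which is $(\kappa\log k)$-Lipschitz.

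The preimage of a uniformly bounded cover of $G$ is a uniformly bounded cover of $\Z^k$, and its multiplicity is no larger. By Lemma~\ref{lattice}, it follows that
$$\ad_G(r)\ge k\qquad\text{whenever}\qquad r\ge2\kappa\log k\,\sqrt{2k\log(2k+2)}.$$
If $c>0$ is small enough, this condition holds with $k=\lceil cr^2/\log^3r\rceil$ for all large $r$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ANWZ}
G.~Arzhantseva, G.~A. Niblo, N.~Wright, and J.~Zhang.
\newblock A characterization for asymptotic dimension growth.
\newblock {\em Algebr. Geom. Topol.}, 18:493--524, 2018.

\bibitem{BF}
J.~Beck and T.~Fiala.
\newblock ``Integer-making'' theorems.
\newblock {\em Discrete Appl. Math.}, 3:1--8, 1981.

\bibitem{BY}
A.~Bernshteyn and J.~Yu.
\newblock Large-scale geometry of Borel graphs of polynomial growth.
\newblock arXiv:2302.04727, 2023.

\bibitem{BO}
N.~P. Brown and N.~Ozawa.
\newblock {\em $C^*$-algebras and finite-dimensional approximations}, volume~88 of {\em Graduate Studies in Mathematics}.
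\newblock American Mathematical Society, 2008.

\bibitem{Dra}
A.~N. Dranishnikov.
\newblock Groups with a polynomial dimension growth.
\newblock {\em Geom. Dedicata}, 119:1--15, 2006.

\bibitem{DS}
A.~N. Dranishnikov and M.~Sapir.
\newblock On the dimension growth of groups.
\newblock {\em J. Algebra}, 347:23--39, 2011. Corrected version: arXiv:1008.3868v4.

\bibitem{Ele}
G.~Elek.
\newblock Uniform local amenability implies Property~A.
\newblock {\em Proc. Amer. Math. Soc.}, 149:2573--2577, 2021.

\bibitem{Gro}
M.~Gromov.
\newblock Asymptotic invariants of infinite groups.
\newblock In {\em Geometric group theory, Vol.~2}, volume 182 of {\em London Math. Soc. Lecture Note Ser.}, pages 1--295. Cambridge University Press, 1993.

\bibitem{GHW}
E.~Guentner, N.~Higson, and S.~Weinberger.
\newblock The Novikov conjecture for linear groups.
\newblock {\em Publ. Math. Inst. Hautes \'Etudes Sci.}, 101:243--268, 2005.

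\bibitem{HR}
N.~Higson and J.~Roe.
\newblock Amenable group actions and the Novikov conjecture.
\newblock {\em J. Reine Angew. Math.}, 519:143--153, 2000.

\bibitem{Kat}
T.~Kato.
\newblock {\em Perturbation theory for linear operators}.
\newblock Springer, second edition, 1976.

\bibitem{KT}
J.~Kleinberg and \'E.~Tardos.
\newblock Approximation algorithms for classification problems with pairwise relationships: metric labeling and Markov random fields.
\newblock {\em J. ACM}, 49:616--639, 2002.

\bibitem{KL}
R.~Krauthgamer and J.~R. Lee.
\newblock The intrinsic dimensionality of graphs.
\newblock {\em Combinatorica}, 27:551--585, 2007.

\bibitem{LS}
H.~B. Lawson and J.~Simons.
\newblock On stable currents and their application to global problems in real and complex geometry.
\newblock {\em Ann. of Math.}, 98:427--450, 1973.

\bibitem{Lov}
L.~Lov\'asz.
\newblock On the ratio of optimal integral and fractional covers.
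\newblock {\em Discrete Math.}, 13:383--390, 1975.

\bibitem{Mat}
J.~Matou\v sek.
\newblock {\em Geometric discrepancy: an illustrated guide}.
\newblock Springer, 1999.

\bibitem{McD}
C.~McDiarmid.
\newblock On the method of bounded differences.
\newblock In {\em Surveys in combinatorics, 1989}, volume 141 of {\em London Math. Soc. Lecture Note Ser.}, pages 148--188. Cambridge University Press, 1989.

\bibitem{Opp}
I.~Oppenheim.
\newblock An intermediate quasi-isometric invariant between subexponential asymptotic dimension growth and Yu's Property~A.
\newblock {\em Internat. J. Algebra Comput.}, 24:909--922, 2014.

\bibitem{Oza}
N.~Ozawa.
\newblock Metric spaces with subexponential asymptotic dimension growth.
\newblock {\em Internat. J. Algebra Comput.}, 22:1250011, 2012.

\bibitem{PV}
L.~Pesenti and A.~Vladu.
\newblock Discrepancy minimization via regularization.
\newblock In {\em Proceedings of the 2023 ACM--SIAM Symposium on Discrete Algorithms}. SIAM, 2023.

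\bibitem{SW}
J.~\v Spakula and N.~Wright.
\newblock Coarse medians and Property~A.
\newblock {\em Algebr. Geom. Topol.}, 17:2481--2498, 2017.

\bibitem{Yu}
G.~Yu.
\newblock The coarse Baum--Connes conjecture for spaces which admit a uniform embedding into Hilbert space.
\newblock {\em Invent. Math.}, 139:201--240, 2000.

\end{thebibliography}

\end{document}
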